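\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{basic*}{Basic RH problem}
\newtheorem*{breather*}{Breather RH problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notations*}{Notations}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ord}{\mathrm{O}}
\newcommand{\ev}{\mathbf{e}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Growth of rogue waves for the NLS equation]{A Riemann--Hilbert approach to the growth of rogue waves for the focusing NLS equation with nonzero boundary conditions}
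\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast a localized perturbation of the plane wave can grow under the focusing nonlinear Schr\"odinger equation $\ii q_t+q_{xx}+2(|q|^2-1)q=0$. If $q(\cdot,0)-1$ is a Schwartz function, then $\limsup_{t\to\pm\infty}\|q(\cdot,t)\|_\infty/|t|\leq 16/(3\pi)$. Equality holds for a residual set of such data. Hence the nonlinear stage of modulational instability is generically unbounded. Linear growth also occurs for arbitrarily small perturbations that decay exponentially at a small rate. Moreover, a generic solution contains arbitrarily accurate copies of every multi-Akhmediev breather. The proofs use a Riemann--Hilbert problem in a uniformizing spectral parameter and require no assumption on eigenvalues or spectral singularities.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

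The focusing nonlinear Schr\"odinger (NLS) equation
\[
\ii\psi_t+\psi_{xx}+2|\psi|^2\psi=0,
\]
which in terms of $q\coloneqq\eul^{-2\ii t}\psi$ reads
\begin{equation}\label{NLS}
\ii q_t+q_{xx}+2(|q|^2-1)q=0,
\end{equation}
is the standard model of modulational instability in deep water and in optical fibers \cite{BF67,ZO09}. It is completely integrable \cite{ZS72}. Its solution $q\equiv1$, the plane wave, is linearly unstable: a perturbation with wave number $k\in(0,2)$ grows like $\exp(k\sqrt{4-k^2}\,t)$.

Many explicit solutions live on this background, among them the Kuznetsov--Ma soliton \cite{K77,M79}, the Peregrine solution \cite{P83} and the Akhmediev breather \cite{AK86}. They serve as models of rogue waves. Their nonlinear superpositions reach any prescribed height \cite{CANB16,BLM20}, but each such superposition is a bounded function of $(x,t)$. Finite-gap solutions are bounded as well \cite{BT17}.

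The fate of a general localized perturbation after the linear stage has been studied by inverse scattering \cite{BK14,BM19}. Zakharov and Gelash \cite{ZG13} described a scenario driven by pairs of breathers. Biondini and Mantzavinos \cite{BM16,BM17} computed the long-time asymptotics in the absence of discrete spectrum. They found a plane wave for $|x|>4\sqrt2\,t$ and a modulated elliptic wave for $|x|<4\sqrt2\,t$. They concluded that the solution remains bounded, and proposed this picture as the universal nonlinear stage of the instability. A pair of eigenvalues was added in \cite{BLiM21}. Besides restricting the discrete spectrum, this analysis assumes exponential decay of the perturbation, so that the reflection coefficient can be continued off the spectrum.

On the PDE side, \eqref{NLS} is locally well-posed in $1+H^s(\R)$ for $s>\frac12$ \cite{Mu17}. Global solutions for all data with five bounded derivatives were recently constructed by Kotani, Wang, Xu and Zhang \cite{KWXZ26}. To our knowledge, it has remained open whether every rapidly decaying perturbation of the plane wave stays bounded and, if not, how fast it can grow.

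We answer both questions for the initial value problem
\begin{subequations}\label{IVP}
\begin{alignat}{2}
&\ii q_t+q_{xx}+2(|q|^2-1)q=0,&\qquad&x,t\in\R,\\
&q(x,0)=1+v_0(x),&&v_0\in\Sch,
\end{alignat}
\end{subequations}
where $\Sch$ is the Schwartz space. We prove that every solution satisfies
\begin{equation}\label{main}
\limsup_{t\to\pm\infty}\frac{\|q(\cdot,t)\|_\infty}{|t|}\leq\frac{16}{3\pi}
\end{equation}
(Theorem~\ref{thm:upper}), and that \emph{equality holds for a residual set of $v_0\in\Sch$} (Theorem~\ref{thm:generic}). So a generic perturbation, however small, produces rogue waves of unbounded height. In particular, the decay hypothesis behind the universal picture cannot be relaxed to Schwartz decay. Theorem~\ref{thm:generic} also gives linear growth for data that decay exponentially at a small rate, and shows that a generic solution reproduces all multi-Akhmediev breathers.

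Our starting point is the scheme used by Boutet de Monvel, Karpenko and Shepelsky \cite{BKS20} for the modified Camassa--Holm equation on a nonzero background. One diagonalizes the background and passes to a uniformizing spectral parameter $\mu$. The data of the resulting Riemann--Hilbert (RH) problem are then treated as free parameters, and solitons arise from poles on the circle $|\mu|=1$. For \eqref{NLS}, the same uniformization appears in \cite{BK14}, and the unit circle carries the unstable modes.

We borrow several other ideas. The use of an entire solution of the Lax pair on a bounded part of the spectral plane goes back to Zhou \cite{Z89} and to Bilman and Miller \cite{BM19}. The dressing construction is that of \cite{ZS79}, and the formula for the height of aligned breathers is known \cite{CANB16}. Describing many poles by a Green potential is in the spirit of \cite{LL83,KMM03}. Baire's theorem was used to produce unbounded orbits in \cite{H14,GG17}. The new ingredients are a maximum principle that estimates the RH problem without solving it, a distribution of poles that saturates this estimate, and a comparison result with no exponential loss in time.

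Section~\ref{sec:2} collects the properties of the Jost solutions. In Section~\ref{sec:3} we set up the RH problem and prove \eqref{main}. In Section~\ref{sec:4} we construct breathers of height close to $\frac{16}{3\pi}T$ that are exponentially close to the plane wave a time $T$ before their peak. In Section~\ref{sec:5} we insert them into localized data and obtain the generic behavior.

\begin{notations*}
The Pauli matrices are $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_2=\left(\begin{smallmatrix}0&-\ii\\\ii&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. For a $2\times2$ matrix $X$, we write $X^{(1)},X^{(2)}$ for its columns and $\|X\|$ for its operator norm. Thus $\|X^{-1}\|=\|X\|/|\det X|$. We put $X^\dagger(\lambda)\coloneqq\overline{X(\bar\lambda)}^{\,T}$. A set is \emph{residual} if it contains a countable intersection of dense open sets.
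\end{notations*}

\section{Lax pair and eigenfunctions}\label{sec:2}

\subsection{Lax pair}

The function $v\coloneqq q-1$ satisfies $\ii v_t+v_{xx}+P(v,\bar v)=0$, where $P$ is a polynomial without constant term. We use the standard local theory for such equations (see \cite{C03,Mu17}). A contraction argument in the algebra $H^1(\R)$ gives a unique maximal solution. On compact subintervals of its lifespan, it depends continuously on $v_0$ in $H^1(\R)$. Since $\|P(v,\bar v)\|_{H^k}\leq C_k(\|v\|_\infty)\|v\|_{H^k}$, one has energy estimates for $\partial_x^lv$ and then for $x^k\partial_x^lv$. They show that, for $v_0\in\Sch$, the solution is a smooth $\Sch$-valued function of $t$ and can be continued as long as $\|v(t)\|_\infty$ stays bounded.

Equation \eqref{NLS} is the compatibility condition of
\begin{equation}\label{Lax}
\Phi_x=U\Phi,\qquad\Phi_t=V\Phi,
\end{equation}
where
\[
U=-\ii\lambda\sigma_3+Q,\qquad V=2\lambda U+\ii\sigma_3\bigl(Q_x+(|q|^2-1)I\bigr),\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
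\]
Both coefficients are traceless, and they are anti-Hermitian for real $\lambda$. For $q\equiv1$ we denote them by $U_0=-\ii\lambda\sigma_3+Q_0$ and $V_0=2\lambda U_0$.

The eigenvalues of $U_0$ are $\pm\ii\rho$ with $\rho^2=\lambda^2+1$. We uniformize this relation by
\begin{equation}\label{unif}
\lambda=\frac12\Bigl(\mu-\frac1\mu\Bigr),\qquad\rho=\frac12\Bigl(\mu+\frac1\mu\Bigr).
\end{equation}
The involution $\mu\mapsto-1/\mu$ preserves $\lambda$ and changes the sign of $\rho$. The set
\[
\Omega\coloneqq\{\mu\mid\Im\mu\geq0,\ |\mu|>1\}
\]
is mapped bijectively onto $\{\Im\lambda\geq0\}\setminus[0,\ii]$, and $\Im\rho\geq0$ on $\Omega$. For $r>1$ we put $\Omega_r\coloneqq\Omega\cap\{|\mu|\geq r\}$ and $\Gamma_r\coloneqq\Omega\cap\{|\mu|=r\}$. Functions of $\lambda$ are regarded as functions of $\mu$ through \eqref{unif}.

Introduce
\[
\ev(\mu)\coloneqq\begin{pmatrix}-\ii/\mu\\1\end{pmatrix},\qquad E(\mu)\coloneqq\frac{I-\ii\mu^{-1}\sigma_1}{\sqrt{1+\mu^{-2}}},\qquad\theta(x,t,\mu)\coloneqq\rho\,(x+2\lambda t),
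\]
where $E$ is defined for $|\mu|>1$ with the principal square root. Then $U_0\ev=\ii\rho\,\ev$ and $U_0E=-\ii\rho E\sigma_3$. So $E\eul^{-\ii\theta\sigma_3}$ solves \eqref{Lax} for $q\equiv1$. Moreover, $\det E=1$, and $E$ is unitary for real $\mu$.

\subsection{Eigenfunctions}

We say that a matrix function $M$ on $\Omega_r$ is \emph{of type $f\in\C$}, with constant $C$, if
\begin{equation}\label{type}
|M_{11}-1|+|M_{22}-1|\leq\frac{C}{|\mu|},\qquad\Bigl|M_{12}+\frac{\ii f}{\mu}\Bigr|+\Bigl|M_{21}+\frac{\ii\bar f}{\mu}\Bigr|\leq\frac{C}{|\mu|^2}.
\end{equation}
Types add under multiplication. If $\det M=1$, then $M^{-1}$ is of type $-f$. For large $|\mu|$, division by $\sqrt{\det M}$ preserves the type. In each case the new constant depends only on the old constants and on bounds for the types.

\begin{proposition}\label{prop:Jost}
Let $q$ be the maximal solution of \eqref{IVP}. There is a matrix function $M(x,t,\mu)$, continuous in $\mu\in\Omega$ and holomorphic in the interior, with the following properties.
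\begin{enumerate}[\rm(i)]
\item $M\eul^{-\ii\theta\sigma_3}$ solves \eqref{Lax}, and neither of its columns vanishes.
\item If $r>1$ and $\|v(t)\|_{W^{2,1}}\leq A$, then $M(x,t,\cdot)$ is of type $q(x,t)$ on $\Omega_r$, with a constant depending only on $A$ and $r$.
\item Under the same assumptions, $\log\|M(x,t,\mu)\|\leq C(A,r)\mu^{-2}$ for real $\mu\in\Omega_r$.
\end{enumerate}
\end{proposition}

\begin{proof}
The substitution $\Phi=EY\eul^{-\ii\theta\sigma_3}$ turns the $x$-equation into $Y_x+\ii\rho[\sigma_3,Y]=WY$, where
\[
W=E^{-1}(Q-Q_0)E=\frac1{\mu^2+1}\begin{pmatrix}-\ii\mu(v+\bar v)&\mu^2v-\bar v\\v-\mu^2\bar v&\ii\mu(v+\bar v)\end{pmatrix}.
\]
We take for $Y^{(2)}=(y_1,y_2)^T$ the solution of the Volterra system
\begin{equation}\label{Volterra}
y_1=\mathcal I[W_{11}y_1+W_{12}y_2],\qquad y_2=1-\int_x^\infty(W_{21}y_1+W_{22}y_2)\,\dd\xi,
\end{equation}
where $\mathcal I[g](x)\coloneqq-\int_x^\infty\eul^{2\ii\rho(\xi-x)}g(\xi)\,\dd\xi$. The column $Y^{(1)}$ is defined in the same way, with the limit $(1,0)^T$ at $x=-\infty$. We set $M\coloneqq EY$.

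On $\Omega_r$ we have $\Im\rho\geq0$ and $\|W\|\leq C|v|$. So the Neumann series converges uniformly, which gives continuity, holomorphy and the bound $|y_1|+|y_2|\leq C$.

(i) Let $\varphi\coloneqq M^{(2)}\eul^{\ii\theta}$, a nonzero solution of the $x$-equation. By compatibility, $\varphi_t-V\varphi$ solves the $x$-equation too. As $x\to+\infty$ we have $M^{(2)}\to E^{(2)}$, $\partial_tM^{(2)}\to0$ and $V\to V_0$. Hence $\eul^{-\ii\theta}E^{-1}(\varphi_t-V\varphi)$ tends to $0$. It therefore solves the homogeneous version of \eqref{Volterra}, and so it vanishes. The first column is treated likewise.

(ii) Integration by parts gives $2\ii\rho\,\mathcal I[g]=g-\mathcal I[g']$. Hence $|\mathcal I[g]|\leq C\|g'\|_{L^1}/|\mu|$ for $g\in W^{1,1}$. Since $|\partial_xy_2|\leq C|v|$ and $|W_{11}|\leq C|v|/|\mu|$, we first get $y_1=\ord(\mu^{-1})$. The second equation in \eqref{Volterra} then gives $|\partial_xy_2|\leq C|v|/|\mu|$ and $y_2=1+\ord(\mu^{-1})$. Consequently $\|\partial_x(W_{12}y_2-v)\|_{L^1}=\ord(\mu^{-1})$, and
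\[
y_1=\mathcal I[v]+\ord(\mu^{-2})=-\frac{\ii v}{\mu}+\ord(\mu^{-2}).
\]
Multiplying by $E$, we obtain \eqref{type} with $f=1+v$ for the second column. The same argument gives $Y_{11}=1+\ord(\mu^{-1})$ and $Y_{21}=-\ii\bar v/\mu+\ord(\mu^{-2})$, which settles the first column.

(iii) For real $\mu$ the lengths of the columns of $M$ do not depend on $x$, so they equal $1$. Thus $\|M\|^2=1+|\overline{M_{11}}M_{12}+\overline{M_{21}}M_{22}|$. By \eqref{type}, the last term is $\ord(\mu^{-2})$.
\end{proof}

\subsection{Spectral data}\label{sec:a}

The function $a(\mu)\coloneqq\det M(x,t,\mu)$ does not depend on $(x,t)$, because $U$ and $V$ are traceless. It has the following properties:
\begin{enumerate}[\textbullet]
\item $a$ is continuous on $\Omega$ and holomorphic in the interior.
\item $|a(\mu)-1|\leq C(A,r)/|\mu|$ on $\Omega_r$ if $\|v_0\|_{W^{2,1}}\leq A$.
\item There are radii $R>1$, arbitrarily close to $1$, such that $a$ has no zero on $\Gamma_R$.
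\end{enumerate}
To see the last one, note that $a$ has at most countably many interior zeros. By Schwarz reflection it vanishes on no real interval. So the set of $R>1$ with $a(R)a(-R)\neq0$ is open and dense, and we remove a countable set from it.

\section{Riemann--Hilbert problem}\label{sec:3}

\subsection{RH problem parametrized by \texorpdfstring{$(x,t)$}{(x,t)}}

Let $\Psi(x,t,\lambda)$ be the solution of $\Psi_t=V\Psi$ with $\Psi(x,0,\lambda)=I$. It is entire in $\lambda$ and has determinant $1$. For $r>1$, let $K_r$ be the closed half-ellipse in the $\lambda$-plane bounded by $\lambda(\Gamma_r)$ and a real segment. It contains $[0,\ii]$, and its height is $\frac12(r+r^{-1})$. By Proposition~\ref{prop:Jost}, for each $(x,t)$ and each $r>1$ the pair $(\Psi,M)$ solves the following problem.

\begin{basic*}
Given $M(x,0,\cdot)$, find $\Psi$, holomorphic in a neighborhood of $K_r\cup\R$, and $M$, continuous on $\Omega_r$ and holomorphic in its interior, satisfying:
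\begin{enumerate}[\textbullet]
\item The \emph{jump} condition on $\partial\Omega_r$:
\begin{equation}\label{jump}
M(x,t,\mu)=\Psi(x,t,\lambda)\,M(x,0,\mu)\,\eul^{2\ii\lambda\rho t\sigma_3}.
\end{equation}
\item The \emph{symmetry} condition: $\Psi$ is unitary for real $\lambda$.
\item The \emph{normalization} condition: $M\to I$ as $\mu\to\infty$.
\end{enumerate}
\end{basic*}

For our pair, \eqref{jump} holds on all of $\Omega$, so we may use two contours at once. Note that $2\lambda\rho=\frac12(\mu^2-\mu^{-2})$ equals $\ii\sin2\alpha$ at $\mu=\eul^{\ii\alpha}$. Thus the jump grows exponentially in $t$ near the unit circle, which reflects the instability.

\subsection{A maximum principle}

We shall estimate the RH problem through the logarithm of the norm, which is subharmonic for a holomorphic matrix function. The first step is to read off the amplitude from this quantity.

\begin{proposition}\label{prop:amp}
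If $N$ is of type $f$, then
\[
|f|\leq\liminf_{s\to+\infty}s\Bigl(\log\|N(\ii s)\|-\frac12\log|\det N(\ii s)|\Bigr).
\]
\end{proposition}

\begin{proof}
Dividing by $\sqrt{\det N}$, we may assume that $\det N=1$. The singular values of $N$ are then $\|N\|^{\pm1}$, so
\[
\bigl(\|N\|-\|N\|^{-1}\bigr)^2=\sum_{j,k}|N_{jk}|^2-2=|N_{11}-\overline{N_{22}}|^2+|N_{12}+\overline{N_{21}}|^2.
\]
At $\mu=\ii s$, \eqref{type} gives $N_{12}+\overline{N_{21}}=-2f/s+\ord(s^{-2})$ and $\|N\|=1+\ord(s^{-1})$. The latter implies $\|N\|-\|N\|^{-1}=2\log\|N\|+\ord(s^{-3})$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:max}
Let $1<r<R$ and $\kappa\geq0$. Let $u$ be continuous on $\Omega_r$, subharmonic in the interior, and tending to $0$ at infinity. Let $p$ be continuous on $K_R$, subharmonic in the interior, and equal to $0$ on $K_R\cap\R$. Assume that
\[
u\leq p+\kappa\ \text{ on }\Gamma_r,\qquad p\leq u+\kappa\ \text{ on }\Gamma_R,\qquad u\leq\kappa r^2\mu^{-2}\ \text{ on }\Omega_r\cap\R.
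\]
Then
\[
\limsup_{s\to+\infty}s\,u(\ii s)\leq\frac{8r\kappa}{1-\omega_*},\qquad\text{where }\ \omega_*\coloneqq\frac4\pi\arctan\frac rR<1.
\]
\end{proposition}

\begin{proof}
Consider the bounded nonnegative harmonic functions
\[
\omega(\mu)\coloneqq\frac2\pi\arg\frac{\mu-r}{\mu+r},\qquad h(\mu)\coloneqq2\Re\frac{\ii r}{\mu+\ii r}
\]
in the interior of $\Omega_r$. We have $\omega=1$ on $\Gamma_r\setminus\{\pm r\}$ and $\omega\leq\omega_*$ on $\Gamma_R$. Also $h\leq2$, and $h\geq r^2\mu^{-2}$ on $\Omega_r\cap\R$.

Let $m\coloneqq\max(0,\max_{\Gamma_r}u)$. The maximum principle, with the exceptional boundary points $\pm r$, gives
\begin{equation}\label{u-bound}
u\leq m\omega+\kappa h\quad\text{in the interior of }\Omega_r.
\end{equation}
Hence $p\leq\omega_*m+3\kappa$ on $\Gamma_R$. By the maximum principle the same bound holds on $K_R$, and in particular on $\Gamma_r$. It follows that $m\leq\omega_*m+4\kappa$, that is, $m\leq4\kappa/(1-\omega_*)$. It remains to insert this into \eqref{u-bound} and to use $s\,\omega(\ii s)\to4r/\pi$, $s\,h(\ii s)\to2r$ and $16/\pi+2<8$.
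\end{proof}

\subsection{Estimating \texorpdfstring{$q(x,t)$}{q(x,t)} from the RH problem}

We replace the phase $2\lambda\rho$ by $2\lambda^2+1=\frac12(\mu^2+\mu^{-2})$. The new phase is real on the unit circle and differs from the old one by $\mu^{-2}$. So we put
\begin{equation}\label{N}
N\coloneqq M(x,t,\mu)\,\eul^{\ii t\mu^{-2}\sigma_3}=\Psi(x,t,\lambda)\,M(x,0,\mu)\,\eul^{\ii t(2\lambda^2+1)\sigma_3}.
\end{equation}
The last factor has norm $\eul^{|t|H}$, where $H(\lambda)\coloneqq|\Im(2\lambda^2)|$. The constant in the next theorem comes from the kink of $H$ along $[0,\ii]$.

\begin{theorem}\label{thm:upper}
For every $v_0\in\Sch$ the solution of \eqref{IVP} is global. For every $\varepsilon>0$ there is a constant $C=C(v_0,\varepsilon)$ such that
\begin{equation}\label{upper}
|q(x,t)|\leq\Bigl(\frac{16}{3\pi}+\varepsilon\Bigr)|t|+C,\qquad x,t\in\R.
\end{equation}
\end{theorem}

\begin{proof}
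It suffices to prove \eqref{upper} on the lifespan of the solution. Choose $R>1$ such that $a\neq0$ on $\Gamma_R$, and let $1<r<R$. Below, $C$ depends on $v_0$, $r$ and $R$, but not on $(x,t)$.

Let $b\coloneqq\frac12(R+R^{-1})$ and introduce the Green potential
\[
G(\lambda)\coloneqq\frac4\pi\int_0^b\log\Bigl|\frac{\lambda+\ii\eta}{\lambda-\ii\eta}\Bigr|\,\eta\,\dd\eta,\qquad\Im\lambda\geq0.
\]
It is continuous, superharmonic in the upper half-plane, and zero on $\R$ and at infinity. Write $\lambda=\xi+\ii\eta$. In the strip $0<\eta<b$ we have $\Delta G=-8\eta\,\delta(\xi)$, while $H=4|\xi|\eta$ gives $\Delta H=8\eta\,\delta(\xi)$. So $G+H$ is harmonic in the interior of $K_R$. Moreover, since $\lambda(\ii s)\sim\ii s/2$,
\begin{equation}\label{G-inf}
\lim_{s\to+\infty}s\,G(\lambda(\ii s))=\frac{16}{\pi}\int_0^b\eta^2\,\dd\eta=\frac{16\,b^3}{3\pi}.
\end{equation}

Fix $(x,t)$ and set
\[
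u\coloneqq\log\|N\|-|t|\,G,\qquad p\coloneqq\log\|\Psi\|-|t|\,(G+H).
\]
These functions are subharmonic in the interiors of $\Omega_r$ and $K_R$, respectively. Also $u\to0$ at infinity, and $p=0$ on the real axis.

By Proposition~\ref{prop:Jost}, $M(x,0,\mu)$ is bounded on $\Omega_r$, uniformly in $x$. By the choice of $R$, its inverse is bounded on $\Gamma_R$, uniformly in $x$. Hence \eqref{N} gives
\[
u\leq p+2|t|H+C\ \text{ on }\Gamma_r,\qquad p\leq u+C\ \text{ on }\Gamma_R.
\]
For real $\mu\in\Omega_r$ we have $u=\log\|M(x,0,\mu)\|\leq C\mu^{-2}$. Finally, $2H\leq r^2-r^{-2}$ on $\Gamma_r$. Thus Proposition~\ref{prop:max} applies with $\kappa=(r^2-r^{-2})|t|+C$.

The matrix $N$ is of type $q(x,t)$, and $\det N=a=1+\ord(\mu^{-1})$. Proposition~\ref{prop:amp} and \eqref{G-inf} therefore yield
\[
|q(x,t)|\leq\Bigl(\frac{16\,b^3}{3\pi}+\frac{8r(r^2-r^{-2})}{1-\frac4\pi\arctan\frac rR}\Bigr)|t|+C.
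\]
By Section~\ref{sec:a}, we can choose $R$ so close to $1$ that the first term in the parentheses is less than $\frac{16}{3\pi}+\frac\varepsilon2$. We then choose $r$ so close to $1$ that the second term is less than $\frac\varepsilon2$.
\end{proof}

\section{From poles on the unit circle to solutions of the NLS equation}\label{sec:4}

\subsection{Breathers}

We now prescribe the RH data instead of computing them from $v_0$. Take angles $0<\alpha_1<\dots<\alpha_n<\frac\pi2$ and constants $c_1,\dots,c_n\in\C\setminus\{0\}$. Put
\[
\mu_j\coloneqq\eul^{\ii\alpha_j},\qquad\lambda_j\coloneqq\ii\sin\alpha_j,\qquad\theta_j\coloneqq\theta(x,t,\mu_j)=x\cos\alpha_j+\ii t\sin2\alpha_j.
\]
The points of the $\mu$-plane above $\lambda_j$ are $\mu_j$ and $-\bar\mu_j$. Those above $\bar\lambda_j$ are $\bar\mu_j$ and $-\mu_j$. The vector
\begin{equation}\label{phi-j}
\varphi_j(x,t)\coloneqq\eul^{\ii\theta_j}\ev(\mu_j)+c_j\eul^{-\ii\theta_j}\ev(-\bar\mu_j)
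\end{equation}
never vanishes, and it solves \eqref{Lax} with $q\equiv1$ and $\lambda=\lambda_j$. Let $b_j(\lambda)\coloneqq(\lambda-\lambda_j)/(\lambda-\bar\lambda_j)$ and $B\coloneqq\prod_jb_j$.

\begin{breather*}
Find a rational matrix function $D(x,t,\lambda)$, with simple poles at $\bar\lambda_1,\dots,\bar\lambda_n$ and no other poles, satisfying:
\begin{enumerate}[\textbullet]
\item The \emph{kernel} conditions $D(\lambda_j)\varphi_j=0$, $j=1,\dots,n$.
\item The \emph{symmetry} $D^\dagger=D^{-1}$ and the \emph{determinant} condition $\det D=B$.
\item The \emph{normalization} $D=I+D^{[1]}\lambda^{-1}+\ord(\lambda^{-2})$ as $\lambda\to\infty$.
\end{enumerate}
\end{breather*}

We use the solution
\begin{equation}\label{D}
D=D_n\cdots D_1,\qquad D_j\coloneqq I-P_j+b_j(\lambda)P_j,
\end{equation}
where $P_j$ is the orthogonal projection onto the nonzero vector $(D_{j-1}\cdots D_1)(\lambda_j)\varphi_j$. It is smooth in $(x,t)$ and in the parameters, and $\|D\|\leq1$ for $\Im\lambda\geq0$.

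To normalize the corresponding eigenfunction, let $\Theta\coloneqq\sum_j\alpha_j$ and
\[
\beta(\mu)\coloneqq\eul^{-\ii\Theta}\prod_j\frac{\mu-\mu_j}{\mu-\bar\mu_j}.
\]
One checks directly that $\beta(\infty)=\eul^{-\ii\Theta}$, $\beta(0)=\eul^{\ii\Theta}$, $\overline{\beta(\bar\mu)}=1/\beta(\mu)$ and $\beta(\mu)\beta(-1/\mu)=B(\lambda)$. We define
\begin{equation}\label{tilde}
\tilde q\coloneqq\eul^{2\ii\Theta}\bigl(1+2\ii D^{[1]}_{12}\bigr),\qquad\tilde M\coloneqq\eul^{\ii\Theta\sigma_3}DE\,\diag\bigl(\beta(-1/\mu),\beta(\mu)\bigr)^{-1}.
\end{equation}
We call $\tilde q$ a \emph{breather of order $n$}. These are the multi-Akhmediev breathers. A translate of $\tilde q$ in $(x,t)$ is again a breather, with different constants $c_j$.

\begin{proposition}\label{prop:breather}
The function $\tilde q$ solves \eqref{NLS}, and $\tilde M\eul^{-\ii\theta\sigma_3}$ solves its Lax pair. The matrix $\tilde M$ is holomorphic for $|\mu|>1$, has determinant $1$, and is of type $\tilde q(x,t)$ on $\Omega_2$. Moreover,
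\begin{equation}\label{M-tilde-bound}
\|\tilde M(x,t,\mu)\|^2\leq4\,\eul^{n\Im\mu},\qquad\mu\in\Omega_8.
\end{equation}
\end{proposition}

\begin{proof}
Let $\hat U\coloneqq(D_x+DU_0)D^{-1}$ and $\hat V\coloneqq(D_t+DV_0)D^{-1}$. The pole of $D^{-1}$ at $\lambda_j$ is simple, and the range of its residue lies in $\ker D(\lambda_j)=\C\varphi_j$. Differentiating $D(\lambda_j)\varphi_j=0$ in $x$ and $t$ shows that $\hat U$ and $\hat V$ are regular at $\lambda_j$. Since $\hat U^\dagger=-\hat U$ and $\hat V^\dagger=-\hat V$, they are regular at $\bar\lambda_j$ too. By Liouville's theorem,
\[
\hat U=-\ii\lambda\sigma_3+\hat Q,\qquad\hat Q=Q_0+\ii[\sigma_3,D^{[1]}],\qquad\hat V=2\lambda\hat U-2\partial_xD^{[1]}.
\]
The matrix $\hat Q$ is off-diagonal and anti-Hermitian, with upper entry $\hat q=1+2\ii D^{[1]}_{12}$.

The off-diagonal part of $D^{[1]}$ equals $-\frac\ii2\sigma_3(\hat Q-Q_0)$. Take the diagonal part of the coefficient of $\lambda^{-1}$ in $D_x+DU_0=\hat UD$. It shows that the diagonal part of $\partial_xD^{[1]}$ is
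\[
\tfrac\ii2\sigma_3(\hat Q^2-Q_0^2)=\tfrac\ii2(1-|\hat q|^2)\sigma_3.
\]
So $(\hat U,\hat V)$ is the pair \eqref{Lax} for $\hat q$. It has the fundamental solution $DE\eul^{-\ii\theta\sigma_3}$, hence $\hat q$ solves \eqref{NLS}. Conjugation by $\eul^{\ii\Theta\sigma_3}$ multiplies $\hat q$ by $\eul^{2\ii\Theta}$. This proves the first assertion. The second follows from \eqref{tilde} and the identities for $\beta$.

For $\mu\in\Omega_8$ we have $\|E\|\leq2$, $|\lambda|\geq3$ and $\Im\lambda\leq\Im\mu$. Since $|\beta|\leq1$ in the upper half-plane, both $|\beta(\mu)|$ and $|\beta(-1/\mu)|$ are at least $|B|$. Thus $\|\tilde M\|\leq2/|B|$. Finally,
\[
|B|^{-2}=\prod_j\Bigl(1+\frac{4\sin\alpha_j\,\Im\lambda}{|\lambda-\lambda_j|^2}\Bigr)\leq\eul^{n\Im\lambda},
\]
which gives \eqref{M-tilde-bound}.
\end{proof}

\subsection{Residue conditions}

In the $\mu$-plane the breather is described by the single rational vector function
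\[
F(\mu)\coloneqq\eul^{\ii\Theta\sigma_3}D(\lambda)\,\ev(\mu)/\beta(\mu).
\]
The symmetry of $D$ can be written as $\overline{D(\bar\lambda)}=\sigma_2D(\lambda)\sigma_2/B(\lambda)$. It gives
\begin{equation}\label{F-sym}
F(-1/\mu)=-\mu\,\sigma_2\overline{F(\bar\mu)},\qquad\tilde M=\frac{1}{\sqrt{1+\mu^{-2}}}\begin{pmatrix}\ii\sigma_2\overline{F(\bar\mu)}&F(\mu)\end{pmatrix}.
\end{equation}
The function $F-\ev$ is regular at $\mu=0$ and at the points $\bar\mu_j$, and it vanishes at infinity. Its only possible poles are simple ones at $\pm\mu_j$. Let $X_j(x,t)\in\C^2$ be the residue at $\mu_j$. By \eqref{F-sym}, the residue at $-\mu_j$ is $-\mu_j\sigma_2\overline{X_j}$. Therefore
\begin{equation}\label{F}
F(\mu)=\ev(\mu)+\sum_j\Bigl(\frac{X_j}{\mu-\mu_j}-\frac{\mu_j\sigma_2\overline{X_j}}{\mu+\mu_j}\Bigr),\qquad\tilde q=1+\ii\sum_j\bigl(X_j-\mu_j\sigma_2\overline{X_j}\bigr)_1.
\end{equation}
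In view of \eqref{phi-j}, the kernel conditions become the residue conditions
\begin{equation}\label{res}
X_j=\gamma_j\,F(-\bar\mu_j),\qquad\gamma_j(x,t)\coloneqq-c_j\,\eul^{-2\ii\theta_j}\,\frac{\beta(-\bar\mu_j)}{\beta'(\mu_j)}.
\end{equation}
We have $|\bar\mu_j+\mu_k|\,|\mu_j-\bar\mu_k|=2\sin(\alpha_j+\alpha_k)$ and $|\mu_j+\mu_k|\,|\mu_j-\mu_k|=2|\sin(\alpha_j-\alpha_k)|$. Hence
\begin{equation}\label{gamma}
|\gamma_j(x,t)|=|c_j|\,\sin2\alpha_j\;\eul^{2t\sin2\alpha_j}\prod_{k\neq j}\frac{\sin(\alpha_j+\alpha_k)}{|\sin(\alpha_j-\alpha_k)|},
\end{equation}
which does not depend on $x$.

Put $\gamma(t)\coloneqq\max_j|\gamma_j(x,t)|$ and $d\coloneqq\min_j\min(\sin\alpha_j,\cos\alpha_j)$. We say that the breather is \emph{quiet at time $t$} if $n\gamma(t)\leq d/2$.

\begin{proposition}\label{prop:quiet}
If $\tilde q$ is quiet at time $t$, then for all $x\in\R$ and $l\geq0$,
\begin{equation}\label{small}
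|\partial_x^l(\tilde q(x,t)-1)|\leq C_l\,n\gamma(t),
\end{equation}
where $C_l$ depends only on $l$. Moreover, $\tilde M(x,t,\cdot)$ is of type $\tilde q(x,t)$ on $\Omega_2$ with an absolute constant.
\end{proposition}

\begin{proof}
The distance from $-\bar\mu_j$ to each point $\pm\mu_k$ is at least $2d$. Let $z_l\coloneqq\max_j|\partial_x^lX_j(x,t)|$. By \eqref{F},
\[
\bigl|\partial_x^l\bigl(F(-\bar\mu_j)-\ev(-\bar\mu_j)\bigr)\bigr|\leq nz_l/d.
\]
Also $|\partial_x^k\gamma_j|\leq2^k\gamma(t)$ and $|\ev(-\bar\mu_j)|=\sqrt2$. Applying Leibniz's rule to \eqref{res}, we find
\[
z_l\leq2^l\sqrt2\,\gamma(t)+\frac12\sum_{k=0}^l\binom lk2^kz_{l-k}.
\]
The term $k=0$ is absorbed by the left-hand side, and induction gives $z_l\leq C_l\gamma(t)$. Now \eqref{small} follows from \eqref{F}. In particular $\sum_j|X_j|\leq3n\gamma(t)\leq\frac32$. So the last assertion follows by expanding \eqref{F} in powers of $\mu^{-1}$ and using \eqref{F-sym}.
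\end{proof}

\subsection{Extremal breathers}

We now place on the circle as many poles as \eqref{gamma} allows.

\begin{proposition}\label{prop:tall}
Let $c<\frac{16}{3\pi}$. There is $\varepsilon>0$ such that, for all sufficiently large $T$, there exists a breather $\tilde q_T$ of order $n\leq2T$ that is quiet at time $-T$ and satisfies
\[
\gamma(-T)\leq\eul^{-2\varepsilon^2T},\qquad|\tilde q_T(0,0)|\geq cT.
\]
\end{proposition}

\begin{proof}
Choose $\varepsilon\in(0,\frac14)$ such that
\begin{equation}\label{eps}
\frac8\pi(1-\varepsilon)\int_\varepsilon^{1-\varepsilon}\sqrt s\,\dd s>c.
\end{equation}
This is possible because the left-hand side tends to $\frac{16}{3\pi}$ as $\varepsilon\to0$. Let $L\coloneqq\frac4\pi(1-\varepsilon)T$. Choose the angles so that $s_j\coloneqq\sin^2\alpha_j$ runs through the points of $L^{-1}\mathbb Z\cap[\varepsilon,1-\varepsilon]$. Then $n\leq2T$ for large $T$, $d\geq\sqrt\varepsilon$, and $\sin2\alpha_j\geq\varepsilon$.

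(i) \emph{The height.} Take $c_j\coloneqq-(1+\ii\bar\mu_j)/(1-\ii\mu_j)$. Then $|c_j|=1$, and $\varphi_j(0,0)$ is a multiple of $(1,1)^T$. By induction on $j$, all projections in \eqref{D} at $(0,0)$ equal $P\coloneqq\frac12\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$. So $D(0,0,\lambda)=I-P+B(\lambda)P$, and \eqref{tilde} gives
\[
|\tilde q_T(0,0)|=1+2\sum_j\sin\alpha_j=2L\int_\varepsilon^{1-\varepsilon}\sqrt s\,\dd s+\ord(1).
\]
By \eqref{eps}, this exceeds $cT$ for large $T$.

(ii) \emph{The residue coefficients.} For $\alpha,\alpha'\in(0,\frac\pi2)$ let
\[
\mathcal K(\alpha,\alpha')\coloneqq\log\frac{\sin(\alpha+\alpha')}{|\sin(\alpha-\alpha')|}=\log\frac{\tan\alpha+\tan\alpha'}{|\tan\alpha-\tan\alpha'|}=2\sum_{l\geq1}\frac{\sin2l\alpha\,\sin2l\alpha'}{l}.
\]
The series comes from $-\log|2\sin u|=\sum_{l\geq1}l^{-1}\cos2lu$ and converges in $L^2$ with respect to $\alpha'$. The middle expression shows that $\mathcal K(\alpha,\cdot)$ is positive, increasing on $(0,\alpha)$, and decreasing on $(\alpha,\frac\pi2)$.

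Hence, for $k\neq j$, the value $\mathcal K(\alpha_j,\alpha_k)$ is at most the mean of $s\mapsto\mathcal K(\alpha_j,\arcsin\sqrt s)$ over the interval of length $1/L$ that starts at $s_k$ and points toward $s_j$. These intervals have disjoint interiors. Since $s=\sin^2\alpha'$ gives $\dd s=\sin2\alpha'\,\dd\alpha'$, we obtain
\[
\sum_{k\neq j}\mathcal K(\alpha_j,\alpha_k)\leq L\int_0^{\pi/2}\mathcal K(\alpha_j,\alpha')\sin2\alpha'\,\dd\alpha'=\frac{\pi L}2\sin2\alpha_j=2(1-\varepsilon)T\sin2\alpha_j.
\]
Then \eqref{gamma} yields $|\gamma_j(x,-T)|\leq\eul^{-2\varepsilon T\sin2\alpha_j}\leq\eul^{-2\varepsilon^2T}$. In particular, the breather is quiet at time $-T$ when $T$ is large.
\end{proof}

\section{Rogue waves}\label{sec:5}

Breathers do not approach $1$ as $|x|\to\infty$, so we have to cut them off. An estimate of the resulting error by Gronwall's inequality would lose a factor $\exp(C\int\|q\|_\infty^2\,\dd t)$. The RH problem gives an estimate with no such loss.

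\begin{proposition}\label{prop:compare}
For every $A>0$ there are constants $r_A\geq8$ and $C_A$ with the following property. Let $q$ solve \eqref{IVP} with $\|v_0\|_{W^{2,1}}\leq A$. Let $\tilde q$ be a breather of order $n$ that is quiet at time $0$, and assume that
\[
q(x,0)=\tilde q(x,0)\quad\text{for }|x-x_0|\leq\ell.
\]
If $r\geq r_A$ and $\ell\geq2n+16r|t|$, then
\[
|q(x_0,t)-\tilde q(x_0,t)|\leq C_A/r.
\]
\end{proposition}

\begin{proof}
By translation we may take $x_0=0$. In this proof $C$ depends only on $A$. Choose $r_A$ so large that $|a-1|\leq\frac12$ on $\Omega_{r_A}$, and replace $M$ by $M/\sqrt a$ there. Then $\det M=\det\tilde M=1$. By Propositions~\ref{prop:Jost} and~\ref{prop:quiet}, the matrix $(M^{-1}\tilde M)(x,0,\cdot)$ is of type $0$, with constant $C$, whenever $|x|\leq\ell$.

(i) \emph{The two sets of data are close.} At $t=0$ the two $x$-equations coincide on $[-\ell,\ell]$. Hence
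\[
(M^{-1}\tilde M)(x,0,\mu)=\eul^{-\ii\rho x\sigma_3}S(\mu)\,\eul^{\ii\rho x\sigma_3},\qquad|x|\leq\ell,
\]
where $S\coloneqq(M^{-1}\tilde M)(0,0,\cdot)$. Evaluate the $(1,2)$ entry at $x=\ell$ and the $(2,1)$ entry at $x=-\ell$. Since $2\Im\rho\geq\frac12\Im\mu$ on $\Omega_8$, we get
\[
|S_{12}|+|S_{21}|\leq C|\mu|^{-2}\eul^{-\frac12\ell\Im\mu}.
\]
After increasing $r_A$ we have $|S_{11}-1|\leq\frac12$. Let $\Lambda\coloneqq\diag(S_{11},S_{11}^{-1})$, which is of type $0$. Using $\det S=1$, we can write
\begin{equation}\label{Z}
S=\Lambda(I+Z),\qquad Z=\begin{pmatrix}0&S_{12}/S_{11}\\S_{11}S_{21}&S_{12}S_{21}\end{pmatrix},\qquad\|Z\|\leq C|\mu|^{-2}\eul^{-\frac12\ell\Im\mu}.
\end{equation}

(ii) \emph{The RH problem for the quotient.} From now on all matrices are evaluated at $(0,t)$. Let $\tilde\Psi$ be the analogue of $\Psi$ for $\tilde q$, and put
\[
\Pi\coloneqq\Psi\tilde\Psi^{-1},\qquad N\coloneqq M\Lambda\tilde M^{-1},\qquad\tau\coloneqq2\lambda\rho t.
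\]
The matrix $\Pi$ is entire in $\lambda$ and unitary for real $\lambda$. The matrix $N$ is continuous on $\Omega_{r_A}$, holomorphic in the interior, and of type $q(0,t)-\tilde q(0,t)$. Both have determinant $1$. Relation \eqref{jump} for $q$ and for $\tilde q$ gives $\Pi=M\eul^{-\ii\tau\sigma_3}S\eul^{\ii\tau\sigma_3}\tilde M^{-1}$, that is,
\[
N^{-1}\Pi=I+\tilde M\,\eul^{-\ii\tau\sigma_3}Z\,\eul^{\ii\tau\sigma_3}\tilde M^{-1}.
\]
We have $|\Im\tau|\leq2|t||\mu|\Im\mu$. So \eqref{M-tilde-bound} and \eqref{Z} imply
\[
\|N^{-1}\Pi-I\|\leq C|\mu|^{-2}\exp\Bigl(\bigl(n+4|t||\mu|-\tfrac12\ell\bigr)\Im\mu\Bigr).
\]
By the assumption on $\ell$, the exponential is at most $1$ on $\Gamma_r$, on $\Gamma_{2r}$, and on the real axis. On these sets, therefore, $\|\Pi^{-1}N\|=\|N^{-1}\Pi\|\leq1+C|\mu|^{-2}$.

(iii) \emph{Conclusion.} Proposition~\ref{prop:max} applies to $u=\log\|N\|$ and $p=\log\|\Pi\|$, with $R=2r$ and $\kappa=Cr^{-2}$. Here $\omega_*=\frac4\pi\arctan\frac12<\frac35$. Proposition~\ref{prop:amp} then gives $|q(0,t)-\tilde q(0,t)|\leq20r\kappa=20C/r$.
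\end{proof}

For $\delta\geq0$, let $\Sch_\delta$ be the Fr\'echet space of smooth functions for which all the norms
\[
\|v\|_{k,\delta}\coloneqq\max_{l\leq k}\,\sup_{x\in\R}\,(1+|x|)^k\eul^{\delta|x|}|\partial_x^lv(x)|,\qquad k\geq0,
\]
are finite. Thus $\Sch_0=\Sch$, and $C_c^\infty(\R)$ is dense in every $\Sch_\delta$.

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Let $v_0\in C_c^\infty(\R)$, let $\tilde q$ be a breather of order $n$ that is quiet at time $-T$, and let $\ell\geq1$ be so large that $v_0=0$ on $[\ell,\infty)$. We define new initial data by
\begin{equation}\label{glue}
v_{0,T}(x)\coloneqq v_0(x)+\chi\Bigl(\frac{x-3\ell}{\ell}\Bigr)\bigl(\tilde q(x-3\ell,-T)-1\bigr),
\end{equation}
and we denote the corresponding solution by $q_T$. At $t=0$, it coincides with the breather $\tilde q(x-3\ell,t-T)$ for $|x-3\ell|\leq\ell$. The added term is supported in $[\ell,5\ell]$, so \eqref{small} gives
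\begin{equation}\label{glue-small}
\|v_{0,T}-v_0\|_{k,\delta}\leq C_k(1+5\ell)^k\,\eul^{5\delta\ell}\,n\gamma(-T).
\end{equation}
We can now describe the generic solution.

\begin{theorem}\label{thm:generic}
There is a residual set $\mathcal G\subset\Sch$ such that, for every $v_0\in\mathcal G$, the solution of \eqref{IVP} has the following properties.
\begin{enumerate}[\rm(i)]
\item It is unbounded, and
\[
\limsup_{t\to+\infty}\frac{\|q(\cdot,t)\|_\infty}{|t|}=\limsup_{t\to-\infty}\frac{\|q(\cdot,t)\|_\infty}{|t|}=\frac{16}{3\pi}.
\]
\item For every breather $\tilde q$, of any order, there are points $(x_k,t_k)$ with $t_k\to+\infty$ such that $q(x+x_k,t+t_k)\to\tilde q(x,t)$ locally uniformly in $\R^2$.
\end{enumerate}
Linear growth also occurs for exponentially decaying data:
\begin{enumerate}[\rm(i)]
\setcounter{enumi}{2}
\item For every $A>0$ and $c<\frac{16}{3\pi}$ there is $\delta>0$ such that both upper limits in {\rm(i)} are at least $c$ for a residual set of $v_0$ in the open set $\mathcal B\coloneqq\{v_0\in\Sch_\delta\mid\|v_0\|_{W^{2,1}}<A\}$.
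\end{enumerate}
\end{theorem}

\begin{proof}
We prove (i) and (iii) together. For $c<\frac{16}{3\pi}$ and an integer $k\geq1$, let
\[
\mathcal O(c,k)\coloneqq\{v_0\mid|q(x,t)|>ct\text{ for some }x\in\R\text{ and some }t>k\}.
\]
By global existence and continuous dependence, this set is open in every $\Sch_\delta$.

Fix $A>0$ and $c'\in(c,\frac{16}{3\pi})$. Let $\varepsilon$ and $\tilde q_T$ be given by Proposition~\ref{prop:tall} for $c'$. Let $\delta\geq0$ satisfy
\begin{equation}\label{delta}
5\delta\,(4+16r_A)<2\varepsilon^2.
\end{equation}
Take $v_0\in C_c^\infty(\R)$ with $\|v_0\|_{W^{2,1}}<A$. Define $v_{0,T}$ by \eqref{glue}, with $\tilde q=\tilde q_T$ and $\ell=(4+16r_A)T$. By \eqref{glue-small} and \eqref{delta}, $v_{0,T}\to v_0$ in $\Sch_\delta$ as $T\to\infty$. In particular, $\|v_{0,T}\|_{W^{2,1}}<A$ for large $T$.

Since $n\leq2T$, we have $\ell\geq2n+16r_AT$. So Proposition~\ref{prop:compare} applies at $(x_0,t)=(3\ell,T)$ with $r=r_A$, and
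\[
|q_T(3\ell,T)|\geq|\tilde q_T(0,0)|-C_A/r_A\geq c'T-C_A/r_A>cT
\]
for large $T$. Thus $v_{0,T}\in\mathcal O(c,k)$ for large $T$, and $\mathcal O(c,k)\cap\mathcal B$ is dense in $\mathcal B$.

Choosing $\delta>0$ in \eqref{delta} and intersecting over $k$ proves (iii) for $t\to+\infty$. For $\delta=0$, condition \eqref{delta} holds for all $A$ and $c$, so every $\mathcal O(c,k)$ is dense in $\Sch$. Intersecting over $k$ and over rational $c<\frac{16}{3\pi}$, and using Theorem~\ref{thm:upper}, proves (i) for $t\to+\infty$. The symmetry $q(x,t)\mapsto\overline{q(x,-t)}$ acts on the data by the homeomorphism $v_0\mapsto\bar v_0$, which preserves $\mathcal B$. This gives the statements for $t\to-\infty$.

To prove (ii), fix a breather $\tilde q$ and an integer $k\geq1$. Let $\mathcal O'(\tilde q,k)$ be the set of $v_0\in\Sch$ for which there are $X\in\R$ and $T>k$ with
\[
\max_{|x|,|t|\leq k}|q(x+X,t+T)-\tilde q(x,t)|<1/k.
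\]
This set is open. To see that it is dense, take $v_0\in C_c^\infty(\R)$ and $A>\|v_0\|_{W^{2,1}}$. By \eqref{gamma}, $\gamma(-T)$ decays exponentially in $T$, so $\tilde q$ is quiet at time $-T$ for large $T$. Define $v_{0,T}$ by \eqref{glue} with $\ell=T^3$. Then $v_{0,T}\to v_0$ in $\Sch$, by \eqref{glue-small}.

For large $T$ we have $\ell-k\geq2n+16T(T+k)$. Hence Proposition~\ref{prop:compare} applies with $r=T$ at every point $(x+3\ell,t+T)$ with $|x|,|t|\leq k$. It gives
\[
|q_T(x+3\ell,t+T)-\tilde q(x,t)|\leq C_A/T.
\]
So $v_{0,T}\in\mathcal O'(\tilde q,k)$ for large $T$.

Now intersect these sets over $k$, over all orders $n$, and over a countable dense set of parameters $(\alpha_j,c_j)_{j=1}^n$. A breather depends continuously on its parameters, locally uniformly in $(x,t)$. Therefore (ii) holds for every breather on the resulting residual set. We take for $\mathcal G$ its intersection with the set found for (i).
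\end{proof}

\begin{remark}
By Baire's theorem, the residual sets above are dense. So linear growth occurs for arbitrarily small $v_0$, both in $\Sch$ and in $\Sch_\delta$ for small $\delta>0$. For a background of amplitude $q_o$, the scaling $q\mapsto q_oq(q_ox,q_o^2t)$ turns the constant in \eqref{main} into $\frac{16}{3\pi}q_o^3$.
\end{remark}

\begin{remark}
The peaks constructed in the proof lie far outside the wedge $|x|<4\sqrt2\,t$, and they grow out of the exponentially small tail of the data. The rate $\delta$ allowed by \eqref{delta} is small. We do not determine the decay rate from which boundedness sets in, and we make no claim that all compactly supported perturbations remain bounded.
\end{remark}

\end{document}
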